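\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate,hyperref}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
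\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}

\begin{document}

\title[Frobenius periods and the symmetric square]{Frobenius periods and the symmetric square $L$-function in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bump--Ginzburg integral for the symmetric square $L$-function of $\GL_n$, and the period which detects representations of orthogonal type, require a metaplectic double cover which does not exist in characteristic two. We settle this case for all $n$ by means of the Frobenius endomorphism. We construct an Eulerian integral for the symmetric square $L$-function and prove that its local gamma factors are the Artin factors. We show that a cuspidal automorphic representation, or a generic local representation, is orthogonal if and only if it is distinguished by the general linear group of the subfield of squares.
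\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a local field of characteristic two, and $F^\square$ its subfield of squares. Put $G_n=\GL_n(F)$, and let $\Fr:(g_{ij})\mapsto(g_{ij}^2)$ be the Frobenius endomorphism of $G_n$. Its image is the closed subgroup $H_n=\GL_n(F^\square)$. We call a smooth complex representation of $G_n$ \emph{distinguished} if it has a nonzero $H_n$-invariant linear form. We call an irreducible representation $\pi$ \emph{orthogonal} if its Langlands parameter $\sigma_\pi$ preserves a nondegenerate symmetric bilinear form. Our main local result is the following (see Proposition \ref{prop gelfand} and Theorem \ref{thm main}).

\begin{thmA}
Let $\pi$ be an irreducible representation of $G_n$. Then $\Hom_{H_n}(\pi,\BC)$ has dimension at most one. If $\pi$ is distinguished, it is orthogonal. If $\pi$ is generic and orthogonal, it is distinguished.
\end{thmA}

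It has a global counterpart (see Theorem \ref{thm period}).

\begin{thmB}
Let $K$ be a global field of characteristic two with ring of adeles $\BA$, and let $\pi$ be a cuspidal automorphic representation of $\GL_n(\BA)$ whose central character has trivial square. The following are equivalent.
\begin{enumerate}
\item The Frobenius period
\[\CP(f)=\int_{\BA^\times\GL_n(K)\backslash \GL_n(\BA)}f(\Fr g)\,dg\]
is nonzero on $\pi$.
\item The function $L(s,\Sym^2\sigma_\pi)$ has a pole at $s=1$.
\item The Galois representation $\sigma_\pi$ attached to $\pi$ is orthogonal.
\end{enumerate}
\end{thmB}

Suppose for instance that $\pi$ is unramified everywhere, so that its spherical vector $f$ is a function on vector bundles of rank $n$ over a curve. Then the local system $\sigma_\pi$ is orthogonal exactly when
\[\sum_{0\leq\deg\CE<n}\frac{f(\Fr^*\CE)}{|\Aut\CE|}\neq0\]
(Corollary \ref{cor bundles}). The period $\CP$ is the residue of an Eulerian integral for the symmetric square $L$-function (Theorem \ref{thm euler}). Its local factors are
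\[Z(s,W,\phi)=\int_{N_n\backslash G_n}W(\Fr g)\,\phi(e_ng)\,|\det g|^s\,dg,\]
where $\phi$ is a Schwartz function on $F^n$ and $W$ is a Whittaker function relative to a character $\psi$ of $F$ trivial on $F^\square$. We determine their functional equation exactly (see Theorem \ref{thm gamma}).

\begin{thmC}
For every irreducible generic representation $\pi$ of $G_n$,
\[Z(1-s,\widetilde W,\widehat\phi)=\gamma(s,\Sym^2\sigma_\pi,\psi)\,Z(s,W,\phi).\]
\end{thmC}

Outside characteristic two these questions have been much studied. Shimura's integral \cite{Shi} was put in adelic form by Gelbart and Jacquet \cite{GJ}. It was extended to $\GL_3$ in \cite{PPS}, to $\GL_n$ by Bump and Ginzburg \cite{BG}, and to twists in \cite{Tak}. There the pole at $s=1$ is governed by a period against two theta functions. The corresponding local notion of distinction was studied by Kable \cite{Kab1}, Yamana \cite{Yam} and Kaplan \cite{Kap}, and the last paper classifies the generic theta-distinguished representations in characteristic zero. For general $n$ the whole theory rests on the double cover of Kazhdan and Patterson \cite{KP}. This cover is built from the quadratic Hilbert symbol, so characteristic two is excluded. In that characteristic the analytic properties of the $L$-function follow from L.~Lafforgue's theorem \cite{Laf}, which we use, and its Langlands--Shahidi local factors are treated in \cite{HL}. To our knowledge, however, no Eulerian integral and no local or global period characterizing orthogonal type were available for general $n$.

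Our approach is to treat the inseparable extension $F/F^\square$ as if it were a Galois quadratic extension. The field $F^\square$ is its own annihilator under $\psi$, and this is what is needed to unfold Flicker's integral for the Asai $L$-function \cite{Fli1}. Every place is now ramified, and for an unramified representation at a ramified place the Asai factor is a symmetric square factor. Our plan accordingly follows the theory of Galois periods. Multiplicity one is proved there in \cite{Fli2}, and distinction is related to poles in \cite{Kab2,AKT,Mat1}. Generic distinguished representations are classified in \cite{Mat2}, standard modules are treated in \cite{Gur}, and the gamma factors are computed in \cite{BP}. Linear forms invariant under the mirabolic subgroup are used in \cite{Ok,AKT}, and we establish their uniqueness by the argument with derivatives of \cite{Mat3} and \cite[Lemma 5.1]{Mat4}.

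Two steps require other arguments. First, there is no involution with fixed points $H_n$. We replace it by the derivation $d/dt$, and view the points of $G_n/H_n$ as connections of square zero. Any two such connections are exchanged by an explicit element of $G_n$, and this gives multiplicity one. Second, we prove Theorem C without multiplicativity, stability, or any ramified computation. A stable bundle on an elliptic curve allows us to globalize two or three cuspidal representations with no further ramification. The quotient of the two gamma factors is then multiplicative in the restriction $\theta$ of the central character to the constant field. It is also invariant under $\theta\mapsto\theta^2$, hence trivial. A density argument gives the general case.

Section \ref{sec prel} fixes the notation. Section \ref{sec pair} contains the orbit computations for $H_n$, and Section \ref{sec local} the basic theory of the local integrals. We prove Theorem B in Section \ref{sec global}, Theorem C in Section \ref{sec gamma}, and Theorem A in Section \ref{sec dist}. We do not classify the nongeneric distinguished representations, for which the last assertion of Theorem A can fail (Remark \ref{rem nongeneric}).

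\section{Preliminaries}\label{sec prel}

\subsection{Additive characters}\label{sec char}

We write $F=k((t))$, $O=k[[t]]$ and $q=|k|$, so that $F=F^\square\oplus tF^\square$. The character
\[\psi_0\Big(\sum a_it^i\Big)=(-1)^{\tr_{k/\BF_2}(a_{-1})}\]
has conductor $O$. For $a\in F$, the character $x\mapsto\psi_0(ax^2)$ is trivial if and only if $a\in F^\square$. So the nontrivial characters of $F/F^\square$ are the $\psi_0(b^2\,\cdot\,)$ with $b\in F^\times$, and $\psi$ always denotes one of them. Note that $\psi^{-1}=\psi$. The Fourier transform $\widehat\phi$ of $\phi\in\CS(F^n)$ is taken with respect to $\psi$ and the self-dual measure.

For a global field $K$ of characteristic two, we choose $T\in K-K^\square$ and let $\psi$ be the character of $K\backslash\BA$ given by the residues of $x\,dT$. Derivatives in $k((t))$ are squares, so each $\psi_v$ is of the above form. Since $K\cap K_v^\square=K^\square$, we have for $a\in K$
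\begin{equation}\label{eq orth}
\int_{K\backslash\BA}\psi(ax^2)\,dx=\begin{cases}1&\text{if }a\in K^\square,\\0&\text{otherwise.}\end{cases}
\end{equation}

\subsection{Groups and derivatives}\label{sec der}

We put $\nu=|\det|$ and $e_n=(0,\dots,0,1)$. We denote by $N_n$ the upper unitriangular subgroup of $G_n$, by $P_n$ the stabilizer of $e_n$, and by $U_n$ the unipotent radical of $P_n$. We set $\bK_n=\GL_n(O)$ and $\bK_n(m)=1+t^mM_n(O)$ for $m\geq1$. For $m\leq n$ the group $G_m$ is embedded in the upper left corner of $G_n$. We extend $\psi$ to $N_n$ by $\psi(u)=\psi(\sum u_{i,i+1})$. This character is trivial on $\Fr(N_n)$.

Representations are smooth and complex. Compact induction $\ind$ is unnormalized, whereas the parabolic product $\times$ and the Jacquet functors are normalized. A group in subscript denotes coinvariants. If $\tau$ has a central character $\omega_\tau$, we define the real number $e(\tau)$ by $|\omega_\tau|=|\cdot|^{e(\tau)}$.

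We use the functors $\Phi^+,\Psi^+$ and the derivatives $\pi^{(j)}$ of \cite[\S3]{BZ2}. The restriction to $P_n$ of any representation $\pi$ of $G_n$ has a filtration with quotients $(\Phi^+)^{j-1}\Psi^+(\pi^{(j)})$, for $1\leq j\leq n$. The term $j=n$ is a subrepresentation, which we call the \emph{bottom piece}. It is an exact functor of $\pi$. If $\Lambda:\pi\to\pi^{(n)}$ is the projection onto the $(N_n,\psi)$-coinvariants, the map $v\mapsto(p\mapsto\Lambda(pv))$ identifies the bottom piece with $\ind_{N_n}^{P_n}(\psi)\otimes\pi^{(n)}$.

Generic representations are irreducible by convention, and $\CW(\pi,\psi)$ denotes the Whittaker model. With $w_n$ the antidiagonal permutation matrix, the formula $\widetilde W(g)=W(w_n{}^tg^{-1})$ gives a bijection from $\CW(\pi,\psi)$ to $\CW(\pi^\vee,\psi)$.

\subsection{Segments and parameters}\label{sec seg}

We refer to \cite{BZ2}, \cite[\S9]{Zel} and \cite{Kud} for the following facts, and to \cite{LRS} for the local Langlands correspondence. Let $\rho$ be unitary cuspidal, and let $x\leq y$ be real numbers with $y-x\in\BZ$. We write $[x,y]_\rho$ for the essentially square integrable representation with cuspidal support $\{\nu^x\rho,\dots,\nu^y\rho\}$. An empty segment stands for the trivial representation of $G_0$. The contragredient of $[x,y]_\rho$ is $[-y,-x]_{\rho^\vee}$. Its nonzero two-block Jacquet modules and its nonzero derivatives are respectively
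\[[z+1,y]_\rho\otimes[x,z]_\rho\qquad\text{and}\qquad[z+1,y]_\rho,\qquad z=x-1,\dots,y.\]
The Jacquet modules and derivatives of a product are filtered by products of those of its factors. In particular, if $\delta$ is a square integrable representation of $G_a$, then
\begin{equation}\label{eq pos}
e(\delta^{(j)})>0\quad\text{whenever }0<j<a\text{ and }\delta^{(j)}\neq0.
\end{equation}

Every irreducible $\pi$ is a quotient of a product $\delta_1\times\dots\times\delta_r$, where $\delta_i=[x_i,y_i]_{\rho_i}$ and the pairs $(y_i,x_i)$ are in nonincreasing lexicographic order, such that $\sigma_\pi=\bigoplus\sigma_{\delta_i}$. Each $\sigma_{\delta_i}$ is an irreducible representation of $W_F\times\mathrm{SL}_2(\BC)$. If $\pi$ is generic, it is the product of the $\delta_i$ in any order. It is tempered when all the $\delta_i$ are unitary.

\subsection{The global correspondence}\label{sec laf}

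Fix an odd prime $\ell$ and an isomorphism $\overline{\mathbb{Q}}_\ell\simeq\BC$. Let $\pi$ be a cuspidal automorphic representation of $\GL_n(\BA)$ with central character of finite order. This condition can always be achieved by an unramified twist. By \cite[Chapters VI and VII]{Laf}, each $\pi_v$ is tempered, and there is an irreducible $\ell$-adic Galois representation $\sigma_\pi$, pure of weight zero, with local parameters $\sigma_{\pi_v}$. Let $S$ be a nonempty finite set of places outside which $\pi$ and $\psi$ are unramified. Grothendieck's functional equation and the product formula \cite{Lau} give
\begin{equation}\label{eq artin}
L^S(s,\Sym^2\sigma_\pi)=L^S(1-s,\Sym^2\sigma_\pi^\vee)\prod_{v\in S}\gamma(s,\Sym^2\sigma_{\pi_v},\psi_v).
\end{equation}
In the cohomological expression of $L^S$, the group $H^1_c$ has weights at most one \cite{Del}, so only $H^2_c$ matters at $s=1$. Hence $L^S(s,\Sym^2\sigma_\pi)$ has a pole at $s=1$ if and only if $\sigma_\pi$ is orthogonal, and the pole is then simple. The local factors are finite and nonzero at $s=1$, so the choice of $S$ is irrelevant.

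\section{The pair $(G_n,H_n)$}\label{sec pair}

\subsection{Connections and multiplicity one}

Let $\partial=d/dt$. By a \emph{connection} on a finite dimensional $F$-vector space $V$ we mean an additive map $\nabla:V\to V$ such that
\[\nabla(av)=\partial(a)v+a\nabla v\quad(a\in F,\ v\in V),\qquad\nabla^2=0.\]
The identity $v=\nabla(tv)+t\nabla v$ shows that $V=\ker\nabla\oplus t\ker\nabla$. Thus connections correspond to $F^\square$-structures on $V$, which is the simplest case of Cartier descent. In particular $G_n$ acts transitively by conjugation on the connections of $F^n$, and $H_n$ is the stabilizer of the coordinatewise derivative $\nabla_0$.

\begin{lem}\label{lm swap}
For every $g\in G_n$ we have $g^{-1}\in H_ngH_n$.
\end{lem}
\begin{proof}
Let $\nabla_1,\nabla_2$ be two connections on $F^n$. The map $A=\nabla_1+\nabla_2$ is $F$-linear. Choose $u$ in the infinite set $t+F^\square$ such that $x=1+uA$ is invertible. Since $\partial u=1$ and $\nabla_i^2=0$,
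\[\nabla_2x=\nabla_2+A+u\nabla_2A=\nabla_1+u\nabla_2\nabla_1=x\nabla_1.\]
By symmetry $\nabla_1x=x\nabla_2$, so $x$ exchanges the two connections. It follows that the pair $(\nabla_0,g\cdot\nabla_0)$ is conjugate to $(g\cdot\nabla_0,\nabla_0)$, hence to $(\nabla_0,g^{-1}\cdot\nabla_0)$.
\end{proof}

\begin{prop}\label{prop gelfand}
If $\pi$ is irreducible and distinguished, then $\pi\simeq\pi^\vee$ and $\Hom_{H_n}(\pi,\BC)$ has dimension one.
\end{prop}
\begin{proof}
We use the method of Gelfand and Kazhdan. By Weil restriction, the action of $H_n\times H_n$ on $G_n$ is algebraic over $F^\square$. Lemma \ref{lm swap} and \cite[6.13, 6.15]{BZ1} then show that every $H_n$-bi-invariant distribution on $G_n$ is invariant under inversion.

Let $\lambda$ be a nonzero invariant form on $\pi$. As $\pi^\vee$ is isomorphic to $g\mapsto\pi({}^tg^{-1})$, we can also fix a nonzero invariant form $\lambda'$ on $\pi^\vee$. The maps $\xi\mapsto\pi^\vee(\xi)\lambda$ and $\xi\mapsto\pi(\xi)\lambda'$ are equivariant surjections from $C_c^\infty(G_n)$ onto $\pi^\vee$ and $\pi$. The distribution $\xi\mapsto\lambda(\pi(\xi)\lambda')$ is bi-invariant, so the form $\langle\pi^\vee(\xi_1)\lambda,\pi(\xi_2)\lambda'\rangle$ is symmetric in $(\xi_1,\xi_2)$. The two surjections therefore have the same kernel. Hence $\pi\simeq\pi^\vee$. Moreover the kernel of the first surjection does not depend on $\lambda$, so $\lambda$ is unique up to a scalar by Schur's lemma.
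\end{proof}

\subsection{Orbits on Grassmannians}

\begin{lem}\label{lm mackey}
Let $0<a<n$, and let $I$ be parabolically induced from a representation $\tau$ of $G_a\times G_{n-a}$. The restriction of $I$ to $H_n$ has a filtration, functorial in $\tau$, with quotients $J_j$ for $0\leq j\leq\min(a,n-a)$. The term with the largest $j$ is a subrepresentation, and $J_0$ is a quotient. With $b=a-j$ and $c=n-a-j$,
\[(J_j)_{H_n}\simeq r_j(\tau)_{H_b\times G_j\times H_c}.\]
Here $r_j(\tau)$ is the Jacquet module of $\tau$ for $G_b\times G_j\times G_j\times G_c$, and $G_j$ is embedded diagonally in the two middle factors.
\end{lem}
\begin{proof}
Write $\nabla=\nabla_0$, and let $E\subset F^n$ be a subspace of dimension $a$. The map $E\to F^n/E$ induced by $\nabla$ is $F$-linear. Let $j$ be its rank and $E_-$ its kernel, which is $\nabla$-stable. Choose a complement $E'$ of $E_-$ in $E$. Then $V'=E'\oplus\nabla E'$ is a $\nabla$-stable $F$-subspace of dimension $2j$ which meets $E_-$ trivially. Choose a $\nabla$-stable subspace $V''$ such that
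\[F^n=E_-\oplus V'\oplus V''.\]
Call an $F$-linear map horizontal if it commutes with the connections. We have the following two properties.
\begin{enumerate}[(i)]
\item A linear map $u$ from $E'$ to a space with a connection has a unique horizontal extension to $V'$, namely $v+\nabla v'\mapsto u(v)+\nabla u(v')$.
\item A linear map $V''\to V'/E'$ has a unique horizontal lift to $V'$. Indeed the kernel $\nabla E'$ of $\nabla$ on $V'$ maps bijectively onto $V'/E'$.
\end{enumerate}
By (i), the $H_n$-orbit of $E$ is determined by $j$. The conditions $j\geq j_0$ are open. We thus get a filtration with quotients $J_j=\ind_S^{H_n}(\delta_Q^{1/2}\tau)$, where $Q$ is the stabilizer of $E$ in $G_n$ and $S=Q\cap H_n$. The coinvariants of $J_j$ are $(\delta_S^{-1}\delta_Q^{1/2}\tau)_S$.

The group $S$ preserves the flag $E_-\subset E+\nabla E=E_-\oplus V'$, and it contains the unipotent radical $U$ of the stabilizer of this flag in $H_n$. By (i),
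\[S=(H_b\times G_j\times H_c)\ltimes U.\]
The group $G_j=\GL(E')$ acts in the same way on $E'$ and on $V'/E'$, once these spaces are identified by $\nabla$. By (i) and (ii), the image of $U$ in $\GL(E)\times\GL(F^n/E)$ is the full unipotent radical of type $(b,j)\times(j,c)$. Finally $|\cdot|_{F^\square}=|\cdot|_F^{1/2}$, so
\[\delta_S(h,g,h')=\nu(h)^{(2j+c)/2}\,\nu(g)^{c-b}\,\nu(h')^{-(b+2j)/2}.\]
This is the product of
\[\delta_Q^{1/2}=\nu(h)^{(j+c)/2}\nu(g)^{(c-b)/2}\nu(h')^{-(b+j)/2}\]
and of the character $\nu(h)^{j/2}\nu(g)^{(c-b)/2}\nu(h')^{-j/2}$ which normalizes $r_j$.
\end{proof}

Taking $j=0$, we see that \emph{a product of distinguished representations is distinguished}.

\subsection{Linear forms invariant under the mirabolic subgroup}

\begin{lem}\label{lm mir}
For $1\leq j\leq n$, a representation $\tau$ of $G_{n-j}$ and $s\in\BC$,
\[\Hom_{\Fr(P_n)}\big((\Phi^+)^{j-1}\Psi^+(\tau),\nu^s\big)\simeq\Hom_{H_{n-j}}(\nu^{1/2}\tau,\nu^s).\]
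\end{lem}
\begin{proof}
The case $j=1$ is the definition of $\Psi^+$. Let $\tau'$ be a representation of $P_{n-1}$. The space of $\Phi^+(\tau')=\ind_{P_{n-1}U_n}^{P_n}(\nu^{1/2}\tau'\otimes\psi)$ consists of the compactly supported sections of a sheaf on $P_{n-1}\backslash G_{n-1}=F^{n-1}-\{0\}$. The group $U_n\simeq F^{n-1}$ acts on the stalk at $y$ by $x\mapsto\psi(yx)$. Taking $\Fr(U_n)$-coinvariants amounts to restricting sections to the closed set where this character is trivial on $\Fr(U_n)$. By Section \ref{sec char} this set is $(F^\square)^{n-1}-\{0\}$, a single $H_{n-1}$-orbit. Hence
\[\Phi^+(\tau')_{\Fr(U_n)}\simeq\ind_{\Fr(P_{n-1})}^{H_{n-1}}(\nu^{1/2}\tau').\]
The modulus character of $\Fr(P_{n-1})$ is $\nu^{1/2}$. Frobenius reciprocity thus gives $\Hom_{\Fr(P_n)}(\Phi^+\tau',\nu^s)\simeq\Hom_{\Fr(P_{n-1})}(\tau',\nu^s)$, and we conclude by induction.
\end{proof}

Let $\pi$ be a generic representation of $G_n$. We say that $s\in\BC$ is \emph{regular} for $\pi$ if none of the $\nu^{s/2}\pi^{(j)}$ with $0<j<n$ has a distinguished irreducible subquotient. If $\tau$ is an irreducible representation of $G_m$ and $\nu^{s/2}\tau$ is distinguished, then $\omega_\tau^2|\cdot|^{ms}=1$. So $s$ is regular outside finitely many values of $q^{-s}$. If $\pi$ is tempered, \eqref{eq pos} shows that every $s$ with $\Re s>0$ is regular. Lemma \ref{lm mir} has the following immediate consequence.

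\begin{cor}\label{cor mir}
Suppose that $s$ is regular for $\pi$. A linear form $\lambda$ on $\pi$ such that $\lambda\circ\pi(\Fr p)=\nu(p)^{1-s}\lambda$ for all $p\in P_n$ is determined by its restriction to the bottom piece, and it is unique up to a scalar.
\end{cor}

\section{The local integrals}\label{sec local}

Here $\pi$ is a generic representation of $G_n$ with central character $\omega$. For $W\in\CW(\pi,\psi)$ and $\phi\in\CS(F^n)$ we define $Z(s,W,\phi)$ as in the introduction, and we put
\[Z_0(s,W)=\int_{N_n\backslash P_n}W(\Fr p)\,\nu(p)^{s-1}\,dp,\]
where $dp$ is right invariant. The measures on $G_n$, $P_n$, $N_n$ and $F^\times$ give volume one to the groups of integral points. The Iwasawa decomposition gives
\begin{equation}\label{eq iwa}
Z(s,W,\phi)=\int_{\bK_n}Z_0(s,\pi(\Fr\kappa)W)\int_{F^\times}\phi(ae_n\kappa)\,\omega(a)^2|a|^{ns}\,d^\times a\,d\kappa.
\end{equation}

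\subsection{Rationality and nonvanishing}

The map $\Fr$ from $N_n\backslash P_n$ to itself is injective, and it is proper by the Iwasawa decomposition. Hence $W\mapsto W\circ\Fr$ maps $\ind_{N_n}^{P_n}(\psi)$ onto $C_c^\infty(N_n\backslash P_n)$. We fix $W_0\in\ind_{N_n}^{P_n}(\psi)$ such that $W_0\circ\Fr$ is supported where $\nu=1$ and has integral one.

\begin{lem}\label{lm basic}
\begin{enumerate}
\item The integrals $Z$ and $Z_0$ converge absolutely for $\Re s$ large. They are rational functions of $q^{-s}$, with a common denominator depending only on $\pi$.
\item The functions $Z_0(s,W)$ are holomorphic at every regular $s$.
\item For each $m\geq1$ there is $\phi_m\in\CS(F^n)$ with $\phi_m(0)=0$ such that $Z(s,W,\phi_m)=1$ for every $\bK_n(m)$-invariant Whittaker function $W$ extending $W_0$. For $m$ large, $\CW(\pi,\psi)$ contains such a function.
\end{enumerate}
\end{lem}
\begin{proof}
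(1) Use the simple roots $a_1,\dots,a_{n-1}$ as coordinates on the diagonal torus of $P_n$. By \cite[Proposition 2.2]{JPSS}, the restriction of $W$ to this torus is a combination, with coefficients in $\CS(F^{n-1})$, of finitely many finite functions depending only on $\pi$. The substitution $a_i\mapsto a_i^2$ preserves this description. The claim is thereby reduced to Tate integrals, using \eqref{eq iwa} for $Z$.

(2) At a pole, the coefficient of the highest polar term occurring in the family $Z_0(s,\cdot)$ is a nonzero linear form with the equivariance of Corollary \ref{cor mir}. It vanishes on the bottom piece, where $Z_0$ is a Laurent polynomial. So the pole is not regular.

(3) If $\phi$ is the characteristic function of $e_n\bK_n(m)$, the integral $Z(s,W,\phi)$ runs over $N_n\backslash P_n\bK_n(m)$. It equals $Z_0(s,W)=1$ times a positive constant depending only on $m$. The last assertion follows from Section \ref{sec der}.
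\end{proof}

\begin{lem}\label{lm at one}
If $\pi$ is tempered, then $Z(s,W,\phi)$ is holomorphic for $\Re s>0$. If moreover $\pi$ is distinguished, then
\[Z(1,W,\phi)=c\,Z_0(1,W)\,\widehat\phi(0),\]
where $c>0$ depends only on $n$, $F$ and $\psi$.
\end{lem}
\begin{proof}
The first claim follows from \eqref{eq iwa} and Lemma \ref{lm basic}(2). Suppose that $\pi$ is distinguished, so that $\omega^2=1$. By Corollary \ref{cor mir} at $s=1$, the form $Z_0(1,\cdot)$ is a multiple of the $H_n$-invariant form. It therefore comes out of the integral \eqref{eq iwa}. What remains is a positive multiple of the integral of $\phi$ over $F^n$.
\end{proof}

\subsection{The functional equation}

\begin{prop}\label{prop fe}
There is a nonzero $\gamma^{\Fr}(s,\pi,\psi)\in\BC(q^{-s})$ such that, for all $W$ and $\phi$,
\[Z(1-s,\widetilde W,\widehat\phi)=\gamma^{\Fr}(s,\pi,\psi)\,Z(s,W,\phi).\]
\end{prop}
\begin{proof}
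Away from their poles, both zeta integrals are bilinear forms $B$ such that
\begin{equation}\label{eq equiv}
B\big(\pi(\Fr g)W,\phi(\,\cdot\,g)\big)=\nu(g)^{-s}B(W,\phi),\qquad g\in G_n.
\end{equation}
If such a form vanishes whenever $\phi(0)=0$, it is zero unless $\omega^2|\cdot|^{ns}=1$. The functions vanishing at $0$ form the representation $\ind_{P_n}^{G_n}(1)$. By Frobenius reciprocity, the restriction of $B$ to them is a linear form as in Corollary \ref{cor mir}. So $B$ is unique up to a scalar outside finitely many values of $q^{-s}$. Lemma \ref{lm basic}, applied to $\pi$ and $\pi^\vee$, shows that the factor of proportionality is rational and nonzero.
\end{proof}

We set
\[c(s,\pi)=\gamma^{\Fr}(s,\pi,\psi)\,/\,\gamma(s,\Sym^2\sigma_\pi,\psi).\]

\begin{lem}\label{lm c}
\begin{enumerate}
\item The function $c(s,\pi)$ does not depend on $\psi$, and $c(s,\nu^u\pi)=c(s+2u,\pi)$ for $u\in\BC$.
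\item Let $\pi$ be unramified, let $W^\circ\in\CW(\pi,\psi_0)$ be spherical with $W^\circ(1)=1$, and let $\phi^\circ$ be the characteristic function of $O^n$. Then
\[Z(s,W^\circ,\phi^\circ)=L(s,\Sym^2\sigma_\pi)\qquad\text{and}\qquad c(s,\pi)=1.\]
\end{enumerate}
\end{lem}
\begin{proof}
(1) The behaviour under twisting follows from $\nu\circ\Fr=\nu^2$. Replace $\psi$ by $\psi(a\,\cdot\,)$ with $a=b^2$, and put $d=\diag(b^{n-1},\dots,b,1)$. Then $W$ is replaced by $W_a=W(\Fr(d)\,\cdot\,)$, and
\begin{equation}\label{eq change}
Z(s,W_a,\phi)=C\,\nu(d)^{-s}Z(s,W,\phi),
\end{equation}
where $C>0$ depends only on $d$. Moreover $\widetilde{W_a}=\omega(a)^{n-1}(\widetilde W)_a$, and $\widehat\phi$ is replaced by $|a|^{n/2}\widehat\phi(a\,\cdot\,)$. Thus $\gamma^{\Fr}$ is multiplied by
\[\omega(a)^{n-1}\cdot\nu(d)^{2s-1}\cdot\omega(a)^2|a|^{n(s-\frac12)}=\omega(a)^{n+1}|a|^{\frac{n(n+1)}2(s-\frac12)}.\]
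The Artin factor is multiplied by the same quantity, because $\Sym^2\sigma_\pi$ has dimension $n(n+1)/2$ and determinant $\omega^{n+1}$.

(2) Let $\alpha=(\alpha_1,\dots,\alpha_n)$ be the Satake parameter, and let $\delta_B$ be the modulus character of the Borel subgroup. By Shintani's formula \cite{Shn}, we have $W^\circ(\Fr t^\mu)=\delta_B(t^\mu)s_{2\mu}(\alpha)$ for dominant $\mu\in\BZ^n$, where $s_{2\mu}$ is a Schur function, and the value is zero for other $\mu$. Littlewood's identity \cite[I.5, Example 5]{Mac} then gives
\[Z(s,W^\circ,\phi^\circ)=\sum_{\mu_1\geq\dots\geq\mu_n\geq0}s_{2\mu}(\alpha)q^{-|\mu|s}=\prod_{i\leq j}(1-\alpha_i\alpha_jq^{-s})^{-1}.\]
Applying this to $\pi$ and to $\pi^\vee$, we get $c(s,\pi)=1$.
\end{proof}

\section{The global integral and the Frobenius period}\label{sec global}

Here $\pi$ is a unitary cuspidal automorphic representation of $G_n(\BA)$ with central character $\omega$, and the groups of Section \ref{sec der} are regarded as algebraic groups over $K$.

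\subsection{The Euler product}

For $\phi\in\CS(\BA^n)$, let
\[\Eis(g,s,\phi)=\nu(g)^s\int_{K^\times\backslash\BA^\times}\sum_{x\in K^n-\{0\}}\phi(axg)\,\omega(a)^2|a|^{ns}\,d^\times a.\]
We recall from \cite[\S4]{JS} that this series converges for $\Re s>1$ and extends meromorphically. It is unchanged when $(g,s,\phi,\omega)$ is replaced by $({}^tg^{-1},1-s,\widehat\phi,\omega^{-1})$. If $\omega^2=1$, it has at most a simple pole at $s=1$, and its residue is a fixed positive multiple of $\widehat\phi(0)$.

On a Siegel set, a cusp form $f\in\pi$ vanishes as soon as one simple root is large \cite{Har}. The map $\Fr$ sends a Siegel set into another one and squares the simple roots. So $f\circ\Fr$ has compact support modulo $\BA^\times G_n(K)$, and
\[I(s,f,\phi)=\int_{\BA^\times G_n(K)\backslash G_n(\BA)}f(\Fr g)\Eis(g,s,\phi)\,dg\]
is a finite sum. With $\widetilde f(g)=f({}^tg^{-1})$, it satisfies
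\begin{equation}\label{eq gfe}
I(s,f,\phi)=I(1-s,\widetilde f,\widehat\phi).
\end{equation}
Unipotent adelic quotients have volume one. We normalize the measure on $G_n(\BA)$ so that the measure on $N_n(\BA)\backslash G_n(\BA)$ is the product of the local ones.

\begin{thm}\label{thm euler}
Suppose that the Whittaker coefficient of $f$ is $W=\prod W_v$ and that $\phi=\prod\phi_v$. Then for every large enough finite set of places $S$,
\[I(s,f,\phi)=L^S(s,\Sym^2\sigma_\pi)\prod_{v\in S}Z(s,W_v,\phi_v).\]
\end{thm}
\begin{proof}
For $1\leq m\leq n$, let $Y_m$ be the standard unipotent radical of type $(m,1,\dots,1)$. Put
\[f_m(g)=\int_{Y_m(K)\backslash Y_m(\BA)}f(yg)\psi(y)\,dy,\]
\[I_m=\int_{P_m(K)Y_m(\BA)\backslash G_n(\BA)}f_m(\Fr g)\,\phi(e_ng)\,\nu(g)^s\,dg.\]
Thus $f_n=f$ and $f_1=W$. Let $m\geq2$, and let $u(x)\in U_m(\BA)$ correspond to $x\in\BA^{m-1}$. As $f$ is cuspidal, the Fourier expansion along $U_m$ is
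\begin{equation}\label{eq fourier}
f_m(u(x)g)=\sum_{\gamma\in P_{m-1}(K)\backslash G_{m-1}(K)}\psi(e_{m-1}\gamma x)\,f_{m-1}(\gamma g).
\end{equation}

We first check that each $I_m$ converges absolutely for $\Re s$ large. The function $f_m$ is bounded, and by \eqref{eq fourier} its support lies in $P_m(K)\operatorname{supp}(W)$. On the support of $W$, the simple roots of the Iwasawa component lie in a compact subset of $\BA$. Write, modulo $Y_m(\BA)$,
\[g=h\prod_{j=m+1}^n\diag(a_j1_j,1_{n-j})\,\kappa,\]
with $h\in G_m(\BA)$, $a_j\in\BA^\times$ and $\kappa$ in the maximal compact subgroup. The group $P_m(K)$ fixes $e_m$ and $\nu$ is trivial on it. So on the support of the integrand, $e_mh$ and the $a_j$ lie in compact subsets of $\BA^m$ and $\BA$, and $\nu(h)$ is bounded. The integrals over the $a_j$ are then majorized by Tate integrals. By the Siegel--Weil mean value formula for $\GL_m$ \cite{Wei}, the set of $h\in P_m(K)\backslash G_m(\BA)$ with $\nu(h)=r$ and $e_mh$ in a given compact set has volume $O(r^{-1})$. Convergence follows.

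Unfolding the Eisenstein series gives $I(s,f,\phi)=I_n$. Now replace $u(x)$ by $\Fr u(x)$ in \eqref{eq fourier} and integrate over $x$. By \eqref{eq orth}, the only terms which survive are those with $e_{m-1}\gamma\in(K^\square)^{m-1}$. Their cosets are exactly those in the image of $\Fr$. Hence
\[\int_{U_m(K)\backslash U_m(\BA)}f_m(\Fr(ug))\,du=\sum_{\gamma\in P_{m-1}(K)\backslash G_{m-1}(K)}f_{m-1}(\Fr(\gamma g)).\]
Since $P_m=G_{m-1}U_m$ and $Y_{m-1}=U_mY_m$, this says that $I_m=I_{m-1}$. Finally $I_1=\prod_vZ(s,W_v,\phi_v)$, and we apply Lemma \ref{lm c}(2).
\end{proof}

The Whittaker coefficient of $\widetilde f$ is $\widetilde W$. Comparing \eqref{eq gfe} with \eqref{eq artin}, for data whose local integrals are nonzero, we obtain the following product formula.

\begin{cor}\label{cor product}
We have $\prod_vc(s,\pi_v)=1$.
\end{cor}

\subsection{The period}

\begin{thm}\label{thm period}
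Suppose that $\omega^2=1$. Then $\CP$ is nonzero on $\pi$ if and only if $L(s,\Sym^2\sigma_\pi)$ has a pole at $s=1$, if and only if $\sigma_\pi$ is orthogonal. For $f$ and $S$ as in Theorem \ref{thm euler},
\[\CP(f)=C_S\,\Res_{s=1}L^S(s,\Sym^2\sigma_\pi)\prod_{v\in S}Z_0(1,W_v),\]
where $C_S>0$ does not depend on $\pi$ or $f$.
\end{thm}
\begin{proof}
The second equivalence was recalled in Section \ref{sec laf}. The residue of $I(s,f,\phi)$ at $s=1$ is a fixed positive multiple of $\widehat\phi(0)\CP(f)$. The $\pi_v$ are tempered, so the local integrals are holomorphic at $s=1$ by Lemma \ref{lm at one}. If the $L$-function has no pole, Theorem \ref{thm euler} shows that $\CP$ vanishes on $\pi$, and the formula is trivial. If it has a pole, choose the data at $S$ as in Lemma \ref{lm basic}(3). Then $I(s,f,\phi)$ has a pole, so $\CP\neq0$. In this case every $\pi_v$ is distinguished, and the formula follows from Lemma \ref{lm at one}.
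\end{proof}

\begin{cor}\label{cor bundles}
Suppose in addition that $\pi$ is everywhere unramified, and let $f\neq0$ be its spherical vector. Then $\sigma_\pi$ is orthogonal if and only if $\sum f(\Fr^*\CE)/|\Aut\CE|\neq0$. The sum runs over the bundles $\CE$ of rank $n$ and degree in $[0,n)$ on the curve of $K$, and $\Fr$ is the absolute Frobenius.
\end{cor}
\begin{proof}
Pulling back by $\Fr$ squares the entries of the transition matrices, so the sum is a positive multiple of $\CP(f)$. Take $\phi=\prod\phi_v^\circ$. By Lemma \ref{lm c}(2) and \eqref{eq change}, the integral $I(s,f,\phi)$ is the product of $L(s,\Sym^2\sigma_\pi)$ and a nowhere vanishing exponential. It remains to take the residue at $s=1$.
\end{proof}

\section{Comparison with the Artin factors}\label{sec gamma}

We return to $F=k((t))$. Let $K$ be the function field of the elliptic curve $y^2+y=x^3$ over $k$. This curve has at least three rational points $v_1,v_2,v_3$, and we identify each $K_{v_i}$ with $F$ as a $k$-algebra. The function $c(s,\pi)$ is invariant under isomorphisms of local fields, by transport of structure and Lemma \ref{lm c}(1).

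\subsection{Globalization}

We use Poincar\'e series, as in \cite{HL}, through the following observation. Let $f\neq0$ be a locally constant function with compact support on $G_n(K)\backslash G_n(\BA)$. Suppose that at some place it generates a representation whose proper Jacquet modules vanish. Then all constant terms of $f$ vanish. Integrating over the centre against a suitable unitary character, and projecting on an irreducible summand of the space of cusp forms, we obtain a nonzero vector in a unitary cuspidal automorphic representation. These operations commute with right translations.

Choose $\beta\in M_n(k)$ with irreducible characteristic polynomial. For $m\geq1$, let $\eta_m$ be the character $1+t^mx\mapsto\psi_0(t^{-1}\tr(\beta x))$ of $\bK_n(m)$. The next fact is well known.

\begin{lem}\label{lm eta}
A representation of $G_n$ generated by an $\eta_m$-eigenvector $v$ has no nonzero proper Jacquet module.
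\end{lem}
\begin{proof}
Let $U$ be a nontrivial standard unipotent radical. By the Iwasawa decomposition, it is enough to see that $\kappa v$ vanishes in the $U$-coinvariants for every $\kappa\in\bK_n$. This vector is an eigenvector for the character attached to a conjugate of $\beta$. That conjugate preserves no nonzero proper subspace of $k^n$, so the character is nontrivial on $U\cap\bK_n(m)$.
\end{proof}

For a cuspidal representation $\rho$ of $G_n$, let $\theta_\rho$ be the restriction of $\omega_\rho$ to $k^\times$.

\begin{lem}\label{lm glob}
Let $r\leq3$, and let $\rho_1,\dots,\rho_r$ be cuspidal representations of $G_n$ with $\prod\theta_{\rho_i}=1$. There is a unitary cuspidal automorphic representation of $G_n(\BA)$, unramified outside $v_1,\dots,v_r$, whose component at each $v_i$ is an unramified twist of $\rho_i$.
\end{lem}
\begin{proof}
An elliptic curve over $k$ carries a geometrically stable bundle $\CE_n$ of rank $n$ and degree one \cite{Ati}. One takes a line bundle $\CE_1$ of degree one, and for $\CE_{i+1}$ the nonsplit extension of $\CE_i$ by the trivial line bundle. Stability gives $\Aut\CE_n=k^\times$. Let $\bK$ be the standard maximal compact subgroup of $G_n(\BA)$. The open $\bK$-orbit in $G_n(K)\backslash G_n(\BA)$ which corresponds to $\CE_n$ is then isomorphic to $k^\times\backslash\bK$.

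By \cite{BK1,BK2}, each $\rho_i$ contains a type $(J_i,\lambda_i)$ with $O^\times\subset J_i\subset\bK_n$. This means in particular that, in a representation generated by its $\lambda_i$-isotypic vectors, every irreducible subquotient is an unramified twist of $\rho_i$. The representation $\lambda=\bigotimes\lambda_i$, extended trivially at the other places, is trivial on the diagonal $k^\times$. So it occurs in the space of functions supported on the above orbit. We conclude by the observation made at the beginning of this subsection.
\end{proof}

Now let $\rho_1,\dots,\rho_r$ be cuspidal representations whose degrees add up to $n$. For $z\in\BC^\times$ put $\chi_z(g)=z^{\val\det g}$, and for $z=(z_i)\in(\BC^\times)^r$ put
\[I_z=\chi_{z_1}\rho_1\times\dots\times\chi_{z_r}\rho_r.\]
Let $D$ be the set of $z$ such that $I_z$ is irreducible and is the component at $v_1$ of a unitary cuspidal automorphic representation which is cuspidal at $v_2$ and unramified elsewhere.

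\begin{lem}\label{lm dense}
The set $D$ is Zariski dense in $(\BC^\times)^r$.
\end{lem}
\begin{proof}
Suppose that it is not. The $z$ for which $I_z$ is reducible also lie in a proper closed subset. So the Bernstein centre \cite{Ber} has a nonzero element $\zeta$, supported on the component of the $I_z$, which vanishes on $I_z$ whenever $z\in D$ or $I_z$ is reducible. Choose $\xi\in C_c^\infty(G_n)$ and $g_0\in G_n$ with $(\zeta\xi)(g_0)\neq0$, where $\zeta$ acts through right translations.

Let $\Xi$ be the function on $G_n(\BA)$ whose factors are $\zeta\xi$ at $v_1$, the character $\eta_m$ extended by zero at $v_2$, and the characteristic function of the maximal compact subgroup elsewhere. Put $f(g)=\sum_{\gamma\in G_n(K)}\Xi(\gamma g)$, and place $g_0$ at $v_1$. The $\gamma$ which contribute to $f(g_0)$ lie in a finite set independent of $m$, and they lie in $\bK_n(m)$ at $v_2$. For $m$ large only $\gamma=1$ remains, so $f\neq0$.

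By Lemma \ref{lm eta}, the function $f$ has a nonzero image in a unitary cuspidal automorphic representation $\pi$ which is cuspidal at $v_2$ and unramified outside $v_1,v_2$. This image belongs to $\zeta\pi$, so $\zeta$ does not vanish on $\pi_{v_1}$. Hence $\pi_{v_1}=I_z$ for some $z$ with $I_z$ irreducible. But then $z\in D$, contrary to the choice of $\zeta$.
\end{proof}

\subsection{The gamma factors}

\begin{prop}\label{prop cusp}
If $\rho$ is a cuspidal representation of $G_n$, then $c(s,\rho)=1$.
\end{prop}
\begin{proof}
Let $r\in\{2,3\}$ and suppose that $\prod_{i\leq r}\theta_{\rho_i}=1$. By Lemma \ref{lm glob}, Corollary \ref{cor product} and Lemma \ref{lm c}, there are $u_i\in\BC$ such that
\begin{equation}\label{eq rel}
\prod_{i\leq r}c(s+u_i,\rho_i)=1.
\end{equation}

Every character $\theta$ of $k^\times$ is of the form $\theta_\rho$ for a cuspidal $\rho$ with $\omega_\rho^2$ ramified. Indeed, an irreducible quotient of $\ind_{k^\times\bK_n(1)}^{G_n}(\theta\otimes\eta_1)$ is cuspidal by Lemma \ref{lm eta}, and we may twist it by a character which is trivial on $k^\times$ and has large order on $1+tO$. For such a $\rho$ every $s$ is regular, and the Tate integral in \eqref{eq iwa} has no pole. The zeta integrals of $\rho$ and $\rho^\vee$ are thus Laurent polynomials, and $\gamma^{\Fr}(s,\rho,\psi)$ is a monomial in $q^{-s}$ by Lemma \ref{lm basic}(3). The Artin factor is a monomial too. Otherwise $\sigma_\rho\otimes\sigma_\rho$ would have inertia invariants, so $\sigma_\rho^\vee$ would be an unramified twist of $\sigma_\rho$, and $\omega_\rho^2$ would be unramified.

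Relation \eqref{eq rel} with $r=2$ now shows that $c(s,\rho)=A(\rho)q^{-m(\rho)s}$ is a monomial for every cuspidal $\rho$, and that the integer $m(\rho)$ depends only on $\theta_\rho$. By the case $r=3$, the map $\theta_\rho\mapsto m(\rho)$ is a homomorphism from a finite group to $\BZ$. Hence $m=0$. The same two relations then show that $A(\rho)$ depends only on $\theta_\rho$ and is multiplicative in it. Finally, the automorphism $\sum a_it^i\mapsto\sum a_i^2t^i$ of $F$ preserves $c$ and replaces $\theta$ by $\theta^2$. Therefore $A(\theta)^2=A(\theta^2)=A(\theta)$, and $A=1$.
\end{proof}

We pass to all generic representations by putting the integrals in families, in the manner of \cite{Mos}.

\begin{thm}\label{thm gamma}
For every generic representation $\pi$ of $G_n$,
\[\gamma^{\Fr}(s,\pi,\psi)=\gamma(s,\Sym^2\sigma_\pi,\psi).\]
\end{thm}
\begin{proof}
Embed $\pi$ in some $I_{z_0}$, and put $\sigma_z=\bigoplus\sigma_{\chi_{z_i}\rho_i}$. For $z\in D$, Corollary \ref{cor product} and Proposition \ref{prop cusp} give
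\begin{equation}\label{eq onD}
\gamma^{\Fr}(s,I_z,\psi)=\gamma(s,\Sym^2\sigma_z,\psi).
\end{equation}
Let $R=\BC[z_1^{\pm1},\dots,z_r^{\pm1}]$, and let $V$ be the $R[G_n]$-module obtained by treating the $z_i$ as indeterminates in $I_z$. The top derivative of a product is the tensor product of the top derivatives, so $V^{(n)}\simeq R$. The projection $\Lambda:V\to R$ specializes to a nonzero Whittaker functional on every $I_z$.

Choose $v$ in the bottom piece of $V$ such that $W(g)=\Lambda(gv)$ restricts to $W_0$ on $P_n$, and choose $m$ such that $\bK_n(m)$ fixes $v$. Let $W_z$ be the specialization of $W$ at $z$. Then $Z(s,W_z,\phi_m)=1$ for all $z$. The quotient $I_{z_0}/\pi$ has zero top derivative, so the bottom piece of $I_{z_0}$ lies in $\pi$, and $W_{z_0}\in\CW(\pi,\psi)$. Consequently $Z(1-s,\widetilde W_z,\widehat\phi_m)$ equals $\gamma^{\Fr}(s,I_z,\psi)$ for $z\in D$, and it equals $\gamma^{\Fr}(s,\pi,\psi)$ for $z=z_0$.

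On the support of the integrand, the simple roots and the last row of $g$ are bounded independently of $z$. So $\val\det g$ is bounded below, and each of its values contributes a finite sum. Thus $Z(1-s,\widetilde W_z,\widehat\phi_m)$ is the specialization of a Laurent series in $q^s$ with coefficients in $R$. The same holds for $\gamma(s,\Sym^2\sigma_z,\psi)$, which is a product over $i\leq j$ of rational functions of $z_iz_jq^{-s}$. By \eqref{eq onD} and Lemma \ref{lm dense}, the two series are equal. We specialize at $z_0$. As an Artin gamma factor depends only on the underlying semisimple representation of $W_F$, we may replace $\sigma_{z_0}$ by $\sigma_\pi$.
\end{proof}

\begin{cor}
If $\pi$ is tempered, the integrals $Z(s,W,\phi)$ span the fractional ideal $L(s,\Sym^2\sigma_\pi)\,\BC[q^{\pm s}]$.
\end{cor}
\begin{proof}
By \eqref{eq equiv} and Lemma \ref{lm basic}, they span a fractional ideal containing $1$. It is generated by an Euler factor $L'(s,\pi)$. Up to a monomial, $\gamma^{\Fr}(s,\pi,\psi)$ is $L'(1-s,\pi^\vee)/L'(s,\pi)$, and by Lemma \ref{lm at one} there is no cancellation in this quotient. The same is true for the Artin factors, so the poles of both $L$-factors are the zeros of the common gamma factor.
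\end{proof}

\section{Distinguished representations}\label{sec dist}

\subsection{Distinction and the pole at zero}

\begin{prop}\label{prop pole}
Let $\pi$ be tempered. If $\pi$ is distinguished, then $\Sym^2\sigma_\pi$ contains the trivial representation. The converse holds if $0$ is regular for $\pi$.
\end{prop}
\begin{proof}
The representation $\Sym^2\sigma_\pi$ contains the trivial one if and only if its $L$-factor has a pole at $0$. By Theorem \ref{thm gamma} and temperedness, this means that $\gamma^{\Fr}(0,\pi,\psi)=0$.

Suppose that $\pi$ is distinguished, so that $\pi^\vee$ is too. Take $W$ and $\phi$ with $Z(s,W,\phi)=1$ and $\phi(0)=0$. By Lemma \ref{lm at one} and Fourier inversion,
\[\gamma^{\Fr}(0,\pi,\psi)=Z(1,\widetilde W,\widehat\phi)=c\,Z_0(1,\widetilde W)\,\phi(0)=0.\]

Conversely, suppose that $\gamma^{\Fr}(0,\pi,\psi)=0$ and that $0$ is regular. If we choose data with $Z(1-s,\widetilde W,\widehat\phi)=1$, then $Z(s,W,\phi)$ has a pole at $0$. As $Z_0$ is holomorphic there, the pole comes from the Tate integral in \eqref{eq iwa}. Hence $\omega_\pi^2=1$, and for all data the pole is at most simple, with residue of the form $\lambda(W)\phi(0)$. The linear form $\lambda$ is nonzero, and it is $H_n$-invariant by \eqref{eq equiv}.
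\end{proof}

\begin{cor}\label{cor ds}
An essentially square integrable representation $\delta$ is distinguished if and only if it is orthogonal.
\end{cor}
\begin{proof}
Either condition implies $\omega_\delta^2=1$, so we may assume that $\delta$ is unitary. Then $0$ is regular by \eqref{eq pos}. Since $\sigma_\delta$ is irreducible, it is orthogonal if and only if $\Sym^2\sigma_\delta$ contains the trivial representation.
\end{proof}

\begin{lem}\label{lm hyp}
For every essentially square integrable representation $\delta$ of $G_a$, the representation $\delta\times\delta^\vee$ is distinguished.
\end{lem}
\begin{proof}
We take $\delta$ unitary, and prove that $\pi_z=\chi_z\delta\times\chi_z^{-1}\delta^\vee$ is distinguished for all $z\in\BC^\times$. If $|z|=1$, then $\pi_z$ is tempered and orthogonal. By \eqref{eq pos}, the only subquotients of its intermediate derivatives with unitary central character are $\chi_z\delta$ and its contragredient. Their central characters have trivial square for finitely many $z$ only. So $\pi_z$ is distinguished for infinitely many $z$, by Proposition \ref{prop pole}.

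Let $R=\BC[z^{\pm1}]$, let $V$ be the $R[G_{2a}]$-module with fibres $\pi_z$, and put $M=V_{H_{2a}}$. The fibres of $M$ are the spaces $(\pi_z)_{H_{2a}}$, so no nonzero polynomial kills $M$. Apply Lemma \ref{lm mackey} to $V$. The subrepresentation $J_a$ has coinvariants $R$, which gives a map $\iota:R\to M$. Let $j<a$ and $b=a-j$. If the corresponding Jacquet module is nonzero, the element $t^21_b$ of $H_b$ acts on it by $\alpha_jz^{2b}$ for some $\alpha_j\in\BC^\times$. So $1-\alpha_jz^{2b}$ kills the coinvariants of $J_j$.

It follows that a nonzero polynomial $p$ kills the cokernel of $\iota$. Then $\iota$ is injective, since otherwise a nonzero polynomial would kill $M$. The quotient $pM$ of $M$ is therefore isomorphic to a nonzero ideal of $R$. It is free of rank one, so every fibre of $M$ is nonzero.
\end{proof}

\subsection{The proof of the main result}

\begin{thm}\label{thm main}
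Every irreducible distinguished representation of $G_n$ is orthogonal. Every generic orthogonal representation of $G_n$ is distinguished.
\end{thm}
\begin{proof}
An orthogonal parameter is a sum of irreducible orthogonal parameters and of pairs $\sigma\oplus\sigma^\vee$ with $\sigma$ irreducible. A generic orthogonal representation is thus a product of representations which are distinguished by Corollary \ref{cor ds} and Lemma \ref{lm hyp}. It is distinguished by Lemma \ref{lm mackey}.

Now let $\pi$ be irreducible and distinguished. Write it as a quotient of $\delta_1\times\dots\times\delta_r$, with $\delta_i=[x_i,y_i]_{\rho_i}$ ordered as in Section \ref{sec seg}. This product is distinguished, and by Proposition \ref{prop gelfand} the multiset of the $\delta_i$ is stable under contragredient. We show by induction on $r$ that these two properties force $\bigoplus\sigma_{\delta_i}$ to be orthogonal. The case $r=0$ is trivial, and $r=1$ is Corollary \ref{cor ds}.

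Let $r\geq2$. Stability under contragredient gives $x_i\geq-y_1$ for all $i$. Put $\tau=\delta_2\times\dots\times\delta_r$ and apply Lemma \ref{lm mackey} to $\delta_1\otimes\tau$. For some $j$, there is a nonzero linear form invariant under $H_b\times G_j\times H_c$ on
\[[z+1,y_1]_{\rho_1}\otimes[x_1,z]_{\rho_1}\otimes\tau',\]
where $\tau'$ is the Jacquet module of $\tau$ for $G_j\times G_c$.

Suppose first that $b>0$. The central character of $[z+1,y_1]_{\rho_1}$ is then trivial on squares, so $z+1=-y_1$. Since $-y_1\leq x_1\leq z+1$, we get $z+1=x_1$, that is, $j=0$. Hence $\delta_1$ and $\tau$ are both distinguished. By Corollary \ref{cor ds} the representation $\delta_1$ is orthogonal, hence self-dual, and the induction hypothesis applies to $\tau$.

Suppose now that $b=0$. The representation $\tau'$ is filtered by representations $A\otimes B$, where $A$ is a product of segments $[z_i+1,y_i]_{\rho_i}$ and $B$ is the product of the $[x_i,z_i]_{\rho_i}$, for $i\geq2$. For one of these terms, $\delta_1^\vee$ is a quotient of $A$ and $B$ is distinguished. In particular $A$ has the same cuspidal support as $\delta_1^\vee=[-y_1,-x_1]_{\rho_1^\vee}$. The element $\nu^{-y_1}\rho_1^\vee$ thus belongs to one of the segments $[z_i+1,y_i]_{\rho_i}$. For this $i$ we must have
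\[\rho_i=\rho_1^\vee,\qquad z_i+1=x_i=-y_1,\qquad y_i\leq-x_1.\]
The contragredient $[-y_i,y_1]_{\rho_1}$ of $\delta_i$ is one of $\delta_1,\dots,\delta_r$, so the lexicographic order gives $-y_i\leq x_1$. Therefore $\delta_i=\delta_1^\vee$, and all the other segments of $A$ are empty. So $B$ is the ordered product of the $\delta_l$ with $l\neq1,i$. The induction hypothesis applies to $B$, and $\sigma_{\delta_1}\oplus\sigma_{\delta_1}^\vee$ is orthogonal.
\end{proof}

\begin{rem}\label{rem nongeneric}
Genericity cannot be dropped from the second assertion. Let $\rho$ be a cuspidal representation of $G_2$ with trivial central character. Its parameter is irreducible and symplectic, so $\rho$ is not distinguished. The Langlands quotient of $\nu^{1/2}\rho\times\nu^{-1/2}\rho$ is orthogonal. Its only nonzero derivative of positive order is $\nu^{-1/2}\rho$ \cite{Zel}, so it is not distinguished, by Lemma \ref{lm mir}.
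\end{rem}

\begin{rem}
Our results include the twisted symmetric square. In characteristic two, squaring is a closed embedding of $F^\times$ into itself, and of $K^\times\backslash\BA^\times$ into itself. So every character $\chi$ of either group is a square $\mu^2$, and $\Sym^2\sigma_\pi\otimes\chi=\Sym^2\sigma_{\pi\otimes\mu}$.
\end{rem}

\end{document}
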